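\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[body={15cm,22cm},centering]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\ho}{\mathrm{hom}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\expec}[1]{\left\langle #1\right\rangle}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\title[The random $p$-Laplacian]{Stationary correctors and convergence rates\\ for the random $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

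\begin{abstract}
We study the stochastic homogenization of the unregularized $p$-Laplace equation $\nabla\cdot a|\nabla u|^{p-2}\nabla u=0$ in dimensions $d\ge2$, for coefficients that satisfy a spectral gap estimate. For $d\ge3$ and $1<p<2d$ we prove that the corrector equation has a stationary solution with finite moments of all orders. For statistically isotropic media and every $1<p<\infty$, we prove that the corrector grows more slowly than any power, and that the two-scale expansion of the Dirichlet problem converges in energy at the rate $\e^{1-\theta}$ for all $\theta>0$. The exponent $1$ cannot be improved. Estimates at these scales were previously known only for non-degenerate operators. The proofs need no information on the critical points of the solutions.
\end{abstract}

\maketitle

\section{Introduction}

\noindent This article concerns the growth of the corrector, and the resulting homogenization error, for the equation
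\begin{equation}\label{eq:eps}
-\nabla\cdot a(\tfrac\cdot\e)|\nabla u_\e|^{p-2}\nabla u_\e=0 .
\end{equation}
Here $1<p<\infty$, and $a$ is a stationary ergodic random field with values in $[\lambda,1]$, $\lambda>0$. Dal Maso and Modica \cite{DM} showed that, for fixed boundary data, $u_\e$ converges to the solution of a deterministic equation $-\nabla\cdot A_\ho(\nabla\bar u)=0$. The map $A_\ho$ is obtained from the corrector equation
\begin{equation}\label{eq:corr}
-\nabla\cdot a|\xi+\nabla\phi_\xi|^{p-2}(\xi+\nabla\phi_\xi)=0\qquad\text{in }\R^d .
\end{equation}
Ergodicity provides a solution with a stationary gradient and sublinear growth. It does not say whether $\phi_\xi$ can itself be chosen stationary, and it gives no rate.

\medskip\noindent
For linear equations, these questions were answered by Gloria and Otto, first on the lattice \cite{GO11} and then in the continuum \cite{GO}. Following Naddaf and Spencer \cite{NS}, they quantified ergodicity by a spectral gap estimate, and they obtained stationary correctors for $d>2$. For nonlinear uniformly elliptic equations, Armstrong and Smart \cite{AS} proved algebraic rates and Fischer and Neukamm \cite{FN} optimal ones. The closest work to ours is that of Clozeau and Gloria \cite{CG}. They obtain optimal estimates for the regularized operator $\nabla\cdot a(1+|\nabla u|^{p-2})\nabla u$ with $p\ge2$, and with $p<\frac{2(d-1)}{d-3}$ if $d\ge4$.

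Clozeau and Gloria leave the case of \eqref{eq:eps} open and explain the obstacle \cite[Section~1.5]{CG}. The linearization of \eqref{eq:corr} has coefficients of size $|\xi+\nabla\phi_\xi|^{p-2}$, so it degenerates on the critical set of the solution. Very little is known about this set when $d>2$. The theory of degenerate linear equations (see \cite{GQ} and the references there) does not apply, since it takes the law of the degeneracy as an assumption. For convergence rates in periodic media we refer to \cite{WXZ}.

\medskip\noindent
Our starting point is the idea behind the gradient bound of \cite{GO}. The spectral gap controls the fluctuations of an average at scale $R$ by $R^{-d/2}$ times the size of the gradient on unit balls. Hole-filling bounds that size by slightly less than $R^{d/2}$ times the size of the gradient at scale $R$, and the estimate closes. We run this argument on the field $V=|g|^{p/2-1}g$, where $g=\xi+\nabla\phi_\xi$. The field $V$ depends in a Lipschitz way on the medium, so that the equation never has to be linearized.

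This gives concentration for Lipschitz functions of $V$. However, only one of the gradient and the flux is such a function. The other one is merely H\"older continuous in $V$, and for $p>2$ it is the gradient. We recover its large-scale averages in two ways. The first one uses that the $2\times2$ minors of two gradients are null Lagrangians and are more regular in $V$ than the gradients themselves. It yields a stationary corrector for $d\ge3$ and $1<p<2d$ (Theorem~\ref{th:1}). The second one tests against differences of correctors with nearby slopes, and transfers the non-degeneracy of $A_\ho$ to the heterogeneous equation. It covers every $p$ for isotropic media (Theorems~\ref{th:2} and~\ref{th:3}). What remains open is listed in Remark~\ref{rem:open}.

\bigskip\noindent
We use the following notation.
\begin{itemize}
\item $\expec\cdot$ is the expectation, and $\|Z\|_{(m)}:=\expec{|Z|^m}^{1/m}$.
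\item $B_R(z)$ is the ball of radius $R$ about $z$, $B(z):=B_1(z)$, and $tB$ is the concentric dilate of a ball $B$.
\item $p'$ is the exponent conjugate to $p$, and $V(\xi):=|\xi|^{p/2-1}\xi$.
\item $\theta>0$ is an arbitrarily small exponent. In proofs it may change by a fixed factor from line to line.
\item $\lesssim$ and $\sim$ hide constants that depend on $d,p,\lambda$, on the constants in the assumptions, and on $\theta$ and $m$.
\item $(f)_R:=e^{R^2\triangle}f$ is the Gaussian average of $f$ at scale $R$, and $[f]_R$ is the convolution of $f$ with $R^{-d}e^{-|\cdot|/R}$.
\end{itemize}

\section{Main results}

\subsection{General framework}

Let $d\ge2$ and $1<p<\infty$. Let $a:\R^d\to[\lambda,1]$ be a stationary ergodic field with continuous realizations. No modulus of continuity enters the estimates.

We recall the qualitative theory, see \cite[Chapter~15]{JKO}. For each $\xi\in\R^d$ there is a unique stationary curl-free field $g_\xi=\xi+\nabla\phi_\xi$, with mean $\xi$ and finite $p$-th moment, whose flux $q_\xi:=a|g_\xi|^{p-2}g_\xi$ is divergence-free. With $A_\ho(\xi):=\expec{q_\xi}$, one has
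\[
\expec{|g_\xi|^p}\lesssim|\xi|^p,\qquad \expec{g_\xi\cdot q_\xi}=\xi\cdot A_\ho(\xi).
\]
The map $A_\ho$ is a homeomorphism of $\R^d$. It is the gradient of the convex $p$-homogeneous function $W_\ho(\xi):=\frac1p\expec{a|g_\xi|^p}$.

As in \cite{CG}, we work with periodic approximations of the medium. Let $\T_L:=\R^d/L\Z^d$ and $\Omega_L:=C(\T_L;[\lambda,1])$. We equip $\Omega_L$ with the distance given by the first formula below, and define the slope of a function $F$ on $\Omega_L$ by the second:
\[
\|b\|_*^2:=\int_{\T_L}\sup_{B(z)}|b|^2\,dz,\qquad
|\partial F|(a):=\limsup_{a'\to a}\frac{|F(a')-F(a)|}{\|a'-a\|_*}.
\]

\begin{defi}[spectral gap]
The field $a$ satisfies (SG) if there are $C_0,\kappa>0$ and, for every $L\ge4$, a stationary random element $a_L$ of $\Omega_L$ coupled with $a$, such that
\begin{align}
\mathrm{var}[F(a_L)]&\le C_0\expec{|\partial F|^2(a_L)}&&\text{for all Lipschitz }F,\label{eq:SG}\\
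\big\langle\sup\nolimits_{B(z)}|a-a_L|\big\rangle&\le C_0L^{-\kappa}&&\text{for all }|z|\le L/4.\label{eq:coupling}
\end{align}
\end{defi}

\begin{defi}[non-degenerate homogenized law]
The field $a$ satisfies (ND) if
\[
|A_\ho(\xi)-A_\ho(\xi')|\sim(|\xi|+|\xi'|)^{p-2}|\xi-\xi'|\qquad\text{for all }\xi\ne\xi'.
\]
\end{defi}

\noindent If the law of $a$ is invariant under rotations, then $W_\ho$ is a positive multiple of $|\xi|^p$ by homogeneity. Hence \emph{isotropic media satisfy (ND) for every $p$}.

\subsection{Statement of the main results}

The first result requires no symmetry. In dimension three it covers the range $1<p<6$.

\begin{theo}\label{th:1}
Assume (SG), $d\ge3$ and $1<p<2d$. For every $|\xi|=1$ there is a unique stationary field $\phi_\xi$ with mean zero such that $\xi+\nabla\phi_\xi=g_\xi$. It satisfies $\|\phi_\xi(0)\|_{(m)}\lesssim1$ for all $m<\infty$.
\end{theo}

\noindent The theorem follows from bounds on spatial averages that hold for all $p$ and $d$. Set
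\[
\beta:=\min\Big\{\frac d2,\ \frac{2d}p,\ 1+\frac dp\Big\}.
\]
Then $\beta>1$ exactly when $d\ge3$ and $p<2d$. Moreover $\beta$ equals the exponent $d/2$ of the central limit theorem when $p\le2$, and also when $p\le4$ and $d\le4$.

\begin{prop}\label{prop:1}
Assume (SG). For all $|\xi|=1$, $R\ge1$, $m<\infty$ and $\theta>0$,
\begin{align}
\|(a|g_\xi|^p)_R-\xi\cdot A_\ho(\xi)\|_{(m)}&\lesssim R^{\theta-d/2},\label{eq:P1}\\
\|(g_\xi)_R-\xi\|_{(m)}&\lesssim R^{\theta-\beta},\label{eq:P2}\\
\|(q_\xi)_R-A_\ho(\xi)\|_{(m)}&\lesssim R^{\theta-\min\{d/2,\,d/p'\}}.\notag
\end{align}
\end{prop}

\noindent A first consequence of Theorem~\ref{th:1} is that the error in the cell formula of \cite{DM} is of surface order.

\begin{corollary}\label{cor:1}
Under the assumptions of Theorem~\ref{th:1}, for all $N\ge1$ and $Q=(0,N)^d$,
\[
0\le\Big\langle\min_{w\in W^{1,p}_0(Q)}\fint_Q\frac ap|\xi+\nabla w|^p\Big\rangle-W_\ho(\xi)\lesssim\frac1N .
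\]
\end{corollary}

\noindent Under (ND) there is no restriction on $p$ or $d$, at the price of an arbitrarily small power.

\begin{theo}\label{th:2}
Assume (SG) and (ND). For all $|\xi|=1$, $R\ge1$, $x\in\R^d$, $m<\infty$ and $\theta>0$,
\begin{gather}
\|(g_\xi)_R-\xi\|_{(m)}+\|(q_\xi)_R-A_\ho(\xi)\|_{(m)}\lesssim R^{\theta-1},\label{eq:T2a}\\
\|\phi_\xi(x)-\phi_\xi(0)\|_{(m)}\lesssim(1+|x|)^\theta.\label{eq:T2b}
\end{gather}
If $d=2$ and $p\le4$, then \eqref{eq:T2b} holds without (ND).
\end{theo}

\noindent We turn to the homogenization error. Let $U$ be a bounded Lipschitz domain. Let $\bar u$ solve $\nabla\cdot A_\ho(\nabla\bar u)=0$ in $U$, and assume that $V(\nabla\bar u)$ is the restriction of a field $\bar V\in H^1\cap L^\infty(\R^d)$. For isotropic media this holds, by interior regularity, whenever $\bar u$ is $p$-harmonic near $\overline U$. Let $u_\e\in\bar u+W_0^{1,p}(U)$ solve \eqref{eq:eps}.

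We use a two-scale expansion with locally frozen slopes, as in \cite{DD,FN,CG}. Let $(\eta_k)_{k\in\sqrt\e\Z^d}$ be a partition of unity obtained by rescaling and translating one smooth nonnegative function, with $\eta_k$ supported in $Q_k:=B_{d\sqrt\e}(k)$. Define $\xi_k$ by $V(\xi_k)=\fint_{Q_k}\bar V$.

\begin{theo}\label{th:3}
Assume (SG) and (ND). For all $0<\e\le1$ and $\theta>0$,
\begin{equation}\label{eq:T3}
\Big\langle\sum_k\int_U\eta_k\,\big|V(\nabla u_\e)-V\big(\xi_k+\nabla\phi_{\xi_k}(\tfrac\cdot\e)\big)\big|^2\Big\rangle\lesssim\e^{1-\theta}.
\end{equation}
The constant also depends on $U$, on the partition, and on $\|\bar V\|_{H^1\cap L^\infty}$.
\end{theo}

\begin{rem}
The exponent $1$ in \eqref{eq:T3} is imposed by the boundary layer. Let $\bar u=\xi\cdot x$, with $\bar V$ constant near $\overline U$. Suppose that $\partial U$ contains a piece of a hyperplane on which $\phi_\xi$ is not almost surely constant. After rescaling, $u_\e-\xi\cdot x-\phi_\xi$ has trace $-\phi_\xi$ there. By the trace inequality, the contribution of each adjacent unit cube is bounded below by a nonnegative stationary variable that is not identically zero. The left-hand side of \eqref{eq:T3} is therefore at least $c\e$ for small $\e$.
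\end{rem}

\begin{rem}\label{rem:open}
We do not know whether a stationary corrector exists when $d\ge3$ and $p\ge2d$. We do not remove the losses $R^\theta$ and $\e^{-\theta}$, and we do not obtain the better rate that \cite{FN,CG} prove for non-degenerate operators in the absence of a boundary. Like these two works we use a differential form of the spectral gap, so the Poisson inclusions of \cite{GO} are not covered.
\end{rem}

\subsection{The example of Gaussian fields}

Let $a=\Gamma(c*W)$, where $W$ is white noise, $\Gamma:\R\to[\lambda,1]$ is Lipschitz, and $|c(x)|+|\nabla c(x)|\lesssim(1+|x|)^{-d-\kappa}$. Let $W_L$ be the periodic extension of the restriction of $W$ to $[-\frac L2,\frac L2)^d$, and set $a_L:=\Gamma(c*W_L)$.

Since $z\mapsto\sup_{B(z)}|c|$ is integrable, Young's inequality gives $\|c*h\|_*\lesssim\|h\|_{L^2(\T_L)}$. Hence \eqref{eq:SG} follows from the Gaussian Poincar\'e inequality. On $B_{L/4+1}(0)$, the Gaussian field $c*(W-W_L)$ and its gradient have variance $\lesssim L^{-2\kappa}$, and \eqref{eq:coupling} follows from Kolmogorov's continuity criterion. Thus (SG) holds. If $c$ is radial, so does (ND).

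\subsection{Structure of the proofs and auxiliary results}\label{sec:aux}

We first introduce notation that treats $p\ge2$ and $p<2$ together. Let $s:=\max\{p,p'\}$. Given $g\in\R^d$ and $a\in[\lambda,1]$, we write $q=a|g|^{p-2}g$, $V=V(g)$, and
\[
(S,H):=(q,g)\quad\text{if }p\ge2,\qquad (S,H):=(g,q)\quad\text{if }p<2 .
\]
Then $|S|\sim|V|^{2/s'}$ and $|H|\sim|V|^{2/s}$. As a function of $V$, the vector $S$ is locally Lipschitz, whereas $H$ is only H\"older continuous if $p\neq2$. For $v,t\ge0$ set
\[
\Phi_v(t):=\min\{v^{4/s-2}t^2,\ t^{s'}\},\qquad \Psi_v(t):=v^{2-4/s}t^2+t^s,
\]
with $\Phi_0(t)=t^{s'}$. These functions are increasing and doubling, uniformly in $v$. For two vectors $g,g'$ and the same $a$, the standard inequalities for the $p$-Laplacian (see \cite{DE}) read
\begin{equation}\label{eq:equiv}
(q-q')\cdot(g-g')\sim|V-V'|^2\sim\Phi_{|V|}(|S-S'|)\sim\Psi_{|V|}(|H-H'|).
\end{equation}
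By Young's inequality, for every $\vartheta>0$,
\begin{equation}\label{eq:young}
tt'\le\vartheta\Phi_v(t)+C_\vartheta\Psi_v(t')\qquad\text{and}\qquad tt'\le C_\vartheta\Phi_v(t)+\vartheta\Psi_v(t').
\end{equation}
If $g'$ comes with another coefficient $a'$, then $D:=|V-V'|+|a-a'||V|$ satisfies
\begin{gather}
|S-S'|\lesssim(|V|+|V'|)^{1-2/s}D,\quad |H-H'|\lesssim D^{2/s},\quad \big|a|g|^p-a'|g'|^p\big|\lesssim(|V|+|V'|)D,\label{eq:SH}\\
D^2\lesssim(q-q')\cdot(g-g')+C|a-a'|^2|V|^2.\label{eq:mono}
\end{gather}
Indeed, \eqref{eq:SH} follows from \eqref{eq:equiv} and $|a-a'|\le1$. For \eqref{eq:mono}, apply \eqref{eq:young} to the additional term $|a-a'||g|^{p-1}|g-g'|$, and use $\Phi_v(tv^{2/s'})+\Psi_v(tv^{2/s})\le3t^2v^2$ for $t\le1$.

We write $\bar S(\xi),\bar H(\xi)$ for the corresponding ordering of $\xi$ and $A_\ho(\xi)$. Under (ND),
\begin{equation}\label{eq:ND}
|V(\xi)-V(\xi')|^2\sim\Phi_{|V(\xi)|}(|\bar S(\xi)-\bar S(\xi')|)\sim\Psi_{|V(\xi)|}(|\bar H(\xi)-\bar H(\xi')|).
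\end{equation}

\medskip\noindent
The auxiliary results concern the periodic corrector $g_\xi^L$ of a medium in $\Omega_L$, together with the associated fields $q^L_\xi,V^L_\xi,S^L_\xi,H^L_\xi$. We drop $L$ and $\xi$ when no confusion can arise. These fields are homogeneous in $\xi$, they are stationary under the law of $a_L$, and $\fint_{\T_L}|g|^p\lesssim|\xi|^p$ for every medium.

An event is \emph{overwhelming} if its complement has probability $\lesssim L^{-m}$ for every $m$. We write $Z\prec z$ if $\{Z\le L^\theta z\}$ is overwhelming for every $\theta>0$, uniformly in all parameters. All variables below are bounded by a power of $L$, and $z$ is bounded below by a negative power of $L$. Hence $Z\prec z$ implies $\|Z\|_{(m)}\lesssim L^\theta z$. Averages at scales $R\in[1,L]$ are Lipschitz in $(x,R)$, with constants polynomial in $L$. By a union bound on a fine grid, estimates of this type for averages hold simultaneously for all $x$ and $R$.

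The first lemma is the nonlinear version of the argument of \cite{GO}.

\begin{lemma}[sensitivity and gradient bound]\label{lem:grad}
Let $|\xi|\lesssim1$. The correctors of two media $a,a'\in\Omega_L$ satisfy
\begin{equation}\label{eq:sens}
\|D\|_{L^2(\T_L)}\lesssim\|a-a'\|_*\sup_z\|V\|_{L^2(B(z))}.
\end{equation}
Under (SG), $\sup_z\int_{B(z)}|V|^2\prec1$.
\end{lemma}

\noindent The second lemma is a quantitative form of the div-curl lemma of Murat and Tartar \cite{Mu}. For the use of Gaussian averages to measure weak norms in homogenization, see \cite{AKM}.

\begin{lemma}[div-curl estimate]\label{lem:dc}
Let $1<\sigma<\infty$, $R\ge1$ and $c\in\R^d$. Let $f,h$ be vector fields on $\R^d$, one curl-free and the other divergence-free, such that $[|f|^\sigma]_R$ and $[|h|^{\sigma'}]_R$ are finite. Then
\begin{equation}\label{eq:dc}
|(f\cdot(h-c))_R|\lesssim\big[|(f)_{R/2}|\,|(h)_{R/2}-c|\big]_R+\frac1R\int_0^{R/2}\big[|(f)_\rho|\,|\rho\nabla(h)_\rho|\big]_R\,d\rho .
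\end{equation}
In particular, let $0<\gamma\le1$, and suppose that everywhere $[|h-c|^{\sigma'}]_R^{1/\sigma'}\le M$ and $|(h)_\rho-c|\le M\rho^{-\gamma}$ for $1\le\rho\le R$. Then
\begin{equation}\label{eq:dc2}
|(f\cdot(h-c))_R|\lesssim MR^{-\gamma}\log(2R)\,[|f|^\sigma]_R^{1/\sigma}.
\end{equation}
\end{lemma}

\noindent Combined with concentration of measure, these lemmas give the periodic version of Proposition~\ref{prop:1}.

\begin{lemma}[averages in the periodic medium]\label{lem:av}
Assume (SG). For $|\xi|=1$, $|\xi'|\lesssim1$ and $1\le R\le L$,
\begin{align}
|(S)_R-\expec S|+|(a|g|^p)_R-\expec{a|g|^p}|&\prec R^{-d/2},\label{eq:avS}\\
|(H)_R-\expec H|&\prec R^{-d/s},\label{eq:avH}\\
[|V_{\xi'}-V_\xi|^2]_R&\prec\expec{|V_{\xi'}-V_\xi|^2}+R^{-d},\label{eq:avV}\\
|(g)_R-\xi|&\prec R^{-\beta}.\label{eq:avg}
\end{align}
\end{lemma}

\noindent The symbol $\prec$ loses a small power of $L$. By the next lemma we may take for $L$ a large power of $R$, which turns this into a small power of $R$.

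\begin{lemma}[periodization error]\label{lem:per}
Assume (SG). There is $\kappa_0\in(0,1]$ such that for $|\xi|\lesssim1$ the field
\[
\Delta_\xi:=|V_\xi-V^L_\xi|^2+|a-a_L|^2|V_\xi^L|^2+|g_\xi-g^L_\xi|+|q_\xi-q^L_\xi|+\big|a|g_\xi|^p-a_L|g^L_\xi|^p\big|
\]
satisfies $\langle(\Delta_\xi)_{\sqrt L}(0)\rangle\lesssim L^{-\kappa_0}$. In particular $|\langle q_\xi^L\rangle-A_\ho(\xi)|\lesssim L^{-\kappa_0}$.
\end{lemma}

\noindent By \eqref{eq:equiv}, stationarity and the periodic corrector equation, it follows that for $|\xi|,|\xi'|\lesssim1$,
\begin{equation}\label{eq:diffV}
\expec{|V^L_{\xi'}-V^L_\xi|^2}\lesssim|A_\ho(\xi')-A_\ho(\xi)|\,|\xi'-\xi|+L^{-\kappa_0}.
\end{equation}

The last lemma replaces the ellipticity of the linearized operator. We call $\tilde H\in L^s_{\mathrm{loc}}$ \emph{admissible} if it is curl-free (when $p\ge2$) or divergence-free (when $p<2$). We write $\tilde V$ for the field associated with $\tilde H$ by the constitutive law with coefficient $a_L$. Pointwise, $|\tilde H-H|$ is only bounded by $|\tilde V-V|^{2/s}$. After averaging, the bound becomes linear up to a small additive error.

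\begin{lemma}[large-scale coercivity]\label{lem:coer}
Assume (SG) and (ND). Let $|\xi|=1$, $\theta>0$ and $\ell:=L^{\kappa_0/2}$. On an overwhelming event the following holds.
\begin{enumerate}
\item[(i)] If $\tilde H$ is admissible on $\R^d$, $\sup_z\|\tilde H\|_{L^s(B(z))}<\infty$ and $1\le R\le\ell$, then everywhere
\[
|(\tilde H-H)_R|\le L^\theta\big([|\tilde V-V|^2]_R^{1/2}+R^{-1}\big).
\]
\item[(ii)] If $B$ is a ball of radius at most $\ell$, $\tilde H\in L^s(2B)$ is admissible and $\psi\in W_0^{1,1}\cap L^\infty(B)$, then
\[
\Big|\int\psi\cdot(\tilde H-H)\Big|\le L^\theta\big(\|\psi\|_{L^2}\|\tilde V-V\|_{L^2(2B)}+\|\nabla\psi\|_{L^1}\big).
\]
\end{enumerate}
Moreover,
\begin{equation}\label{eq:avH2}
|(H)_R-\expec H|\prec R^{-1}\qquad\text{for }1\le R\le\ell .
\end{equation}
\end{lemma}

\noindent We shall use the following kernel bounds without comment. For any field $f$ and any constant $c$,
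\[
|(f)_R|+R|\nabla(f)_R|\lesssim[|f|]_R,\qquad R|\nabla(f)_R|\lesssim[|(f)_{R/2}-c|]_R .
\]
For $f\ge0$ we have $[[f]_\rho]_R\lesssim[f]_R$ if $\rho\le R/2$, and $[f]_R\lesssim\sup_z\int_{B(z)}f$ if $R\ge1$. If $f\ge0$ is $L$-periodic and $R\le L$, then $[f]_R\lesssim R^{-d}\int_{\T_L}f$.

\section{Proofs of the main results}

\subsection{Proof of Proposition~\ref{prop:1} and of \eqref{eq:T2a}}

Let $F$ be one of $g_\xi$, $q_\xi$, $a|g_\xi|^p$, and let $F^L$ be its periodic counterpart. Let $\gamma\le d/2$ be the claimed exponent. By Lemma~\ref{lem:av}, and by \eqref{eq:avH2} under (ND),
\[
|(F^L)_R-\expec{F^L}|\prec R^{-\gamma}\qquad\text{for }1\le R\le L^{\kappa_0/2}.
\]
Given $t\ge2$ and $R\ge1$, choose $L:=(tR)^K$ with $K:=(m+d+1)/\kappa_0$. By the semigroup property, $(\Delta_\xi)_{\sqrt L}(0)$ is an average of the values $(\Delta_\xi)_R(x)$. Lemma~\ref{lem:per} thus provides a deterministic $x$ with $\expec{(\Delta_\xi)_R(x)}\lesssim L^{-\kappa_0}$. At this point,
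\[
|(F)_R(x)-\expec F|\le|(F^L)_R(x)-\expec{F^L}|+(\Delta_\xi)_R(x)+CL^{-\kappa_0}.
\]
The first term exceeds $L^{\theta/K}R^{-\gamma}=(tR)^\theta R^{-\gamma}$ with probability $\lesssim t^{-m-1}$. By Markov's inequality, the second term exceeds $R^{-\gamma}$ with probability $\lesssim R^\gamma L^{-\kappa_0}\le t^{-m-1}$. Since $F$ is stationary, we obtain for $\theta\le1$
\[
\PP\big[|(F)_R(0)-\expec F|>CtR^{\theta-\gamma}\big]\lesssim t^{-m-1}.
\]
Integrating in $t$ concludes the proof.\qed

\subsection{Proof of Theorem~\ref{th:1}, of \eqref{eq:T2b} and of Corollary~\ref{cor:1}}

We may assume $m\ge p$. For a stationary field $Z$, let $|||Z|||$ be the $m$-th moment norm of $\|Z\|_{L^p(B_2(0))}$. This norm is translation invariant. By \eqref{eq:P1} with $R=1$ we have $|||g_\xi|||\lesssim1$. Together with \eqref{eq:P2} and Minkowski's inequality, this gives
\[
|||\rho\nabla(g_\xi)_\rho|||\lesssim|||(g_\xi)_{\rho/2}-\xi|||\lesssim(1+\rho)^{\theta-\beta}\qquad\text{for all }\rho>0 .
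\]
Define the stationary mean-zero field
\[
\phi^R:=-\int_0^R2\rho\,\nabla\cdot(g_\xi)_\rho\,d\rho .
\]
Since $g_\xi$ is curl-free, $\nabla\nabla\cdot(g_\xi)_\rho=\triangle(g_\xi)_\rho$, and therefore $\nabla\phi^R=g_\xi-(g_\xi)_R$.

If $\beta>1$, take $\theta<\beta-1$. Then $\phi^R$ converges in $|||\cdot|||$, as $R\uparrow\infty$, to a stationary field $\phi_\xi$ with $\nabla\phi_\xi=g_\xi-\xi$. Every solution $u$ of $\nabla\cdot a|\nabla u|^{p-2}\nabla u=0$ is continuous and satisfies $|u(0)|\lesssim\|u\|_{L^p(B_2(0))}$, see \cite{Se}. Applied to $u=\xi\cdot x+\phi_\xi$, this gives the moment bound. Uniqueness follows from ergodicity, and Theorem~\ref{th:1} is proved.

For \eqref{eq:T2b} the same computation applies with $1$ in place of $\beta$: this is \eqref{eq:T2a} under (ND), and $\beta=1$ if $d=2$ and $p\le4$. Take $R=1+|x|$. Then $|||\phi^R|||\lesssim R^\theta$, and $\nabla(\phi_\xi-\phi^R)=(g_\xi)_R-\xi$ has moments $\lesssim R^{\theta-1}$. Hence $\|\fint_{B_2(x)}\phi_\xi-\fint_{B_2(0)}\phi_\xi\|_{(m)}\lesssim R^\theta$. The local bound of \cite{Se} and Poincar\'e's inequality allow us to replace the averages by point values.

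For the upper bound in Corollary~\ref{cor:1}, take $w=\zeta\phi_\xi$ with $\zeta:=\min\{1,\dist(\cdot,\partial Q)\}$. For the lower bound, convexity and $\nabla\cdot q_\xi=0$ give
\[
\fint_Q\frac ap|\xi+\nabla w|^p\ge\fint_Q\Big(\frac ap|g_\xi|^p+q_\xi\cdot(\xi-g_\xi)\Big)\qquad\text{for all }w\in W^{1,p}_0(Q).
\]
The right-hand side has mean $W_\ho(\xi)$.\qed

\subsection{Proof of Theorem~\ref{th:3}}

The proof has five steps. We may assume that $\e$ is small.

\step1 Rescaling and reduction to a periodic medium.

\noindent Set $N:=1/\e$ and $r:=\sqrt N$. We dilate lengths by $N$, preserving gradients, and keep the names $U,\bar u,\bar V,\eta_k,Q_k$. The solution is now called $u$. We retain only those $k$ for which $Q_k$ meets $U$, and write $g_k,V_k,\dots$ for the corrector fields of slope $\xi_k$. The claim becomes
\begin{equation}\label{eq:goal}
\expec I\lesssim N^{d-1+\theta},\qquad I:=\sum_k\int_U\eta_k|V(\nabla u)-V_k|^2 .
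\end{equation}
Take $L:=N^{2d/\kappa_0}$, so that $\ell\ge N$. There are $\lesssim N^d$ indices $k$. As in the proof of Proposition~\ref{prop:1}, there is a deterministic $x$ with
\[
\Big\langle\int_{x+U}\sum_k\Delta_{\xi_k}\Big\rangle\lesssim N^{2d}L^{-\kappa_0}=1 .
\]
We translate both media by $x$, which changes neither law. Let $u^L$ and $I^L$ be the analogues of $u$ and $I$ for the medium $a_L$ and its periodic correctors. Integrating \eqref{eq:mono} gives
\[
\int_U|V(\nabla u)-V(\nabla u^L)|^2\lesssim\int_U|a-a_L|^2|V(\nabla u^L)|^2\lesssim I^L+\int_U\sum_k\Delta_{\xi_k}.
\]
Thus $\expec I\lesssim\expec{I^L}+1$. From now on the medium is $a_L$, and we drop the index $L$.

Write $j\sim k$ if $Q_j$ meets $3Q_k$, and set
\[
v_k:=|V(\xi_k)|\lesssim1,\qquad \delta_k^2:=r^{-2}+r^2\fint_{5Q_k}|\nabla\bar V|^2 .
\]
Since $\int|\nabla\bar V|^2\lesssim N^{d-2}$, we have
\begin{equation}\label{eq:sumdelta}
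\sum_kr^d\delta_k^2\lesssim N^{d-1}.
\end{equation}
Poincar\'e's inequality, \eqref{eq:diffV} and (ND) give the first bound below for $j\sim k$. The second one then follows from \eqref{eq:SH} and H\"older's inequality:
\begin{equation}\label{eq:neigh}
\begin{gathered}
\fint_{5Q_k}|\bar V-V(\xi_k)|^2+|V(\xi_j)-V(\xi_k)|^2+\expec{|V_j-V_k|^2}\lesssim\delta_k^2,\\
\|S_j-S_k\|_{(s')}\lesssim\min\{1,\delta_k\}.
\end{gathered}
\end{equation}

\step2 Gluing of gradients and fluxes.

\noindent For a curl-free field $g$ and a divergence-free field $q$, define the potentials
\[
\Pi g:=-\int_0^N2\rho\,\nabla\cdot(g)_\rho\,d\rho,\qquad
(\Pi q)_{il}:=-\int_0^N2\rho\,(\partial_lq_i-\partial_iq_l)_\rho\,d\rho .
\]
Then $\nabla\Pi g=g-(g)_N$ and $\nabla\cdot\Pi q=q-(q)_N$, and $\Pi q$ is skew-symmetric. We split $\Pi=\Pi'+\Pi''$ according to $\rho\le1$ and $\rho>1$.

Let $F\in\{S,H\}$, with $\sigma=s'$ for $S$ and $\sigma=s$ for $H$. By \eqref{eq:avS}, \eqref{eq:avH2}, Lemmas~\ref{lem:grad} and~\ref{lem:per}, and homogeneity,
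\begin{equation}\label{eq:pot1}
|\Pi''F_j|+N|(F_j)_N-\bar F(\xi_j)|+N^2|\nabla(F_j)_N|\prec v_j^{2/\sigma}.
\end{equation}
By Young's convolution inequality, the Calder\'on--Zygmund estimate on $\T_L$ and stationarity,
\begin{equation}\label{eq:pot2}
\|\Pi'f\|_{(\sigma)}+\|\nabla\Pi f\|_{(\sigma)}\lesssim\|f\|_{(\sigma)}\qquad\text{for }f=F_j\text{ and }f=F_j-F_k .
\end{equation}

Let $\zeta$ be a Lipschitz cut-off that vanishes where $\dist(\cdot,\partial U)\le1$ and equals one where this distance is at least $2$. Set
\[
\hat g:=\nabla\Big(\bar u+\zeta\sum_j\eta_j\Pi g_j\Big),\qquad
\hat q:=A_\ho(\nabla\bar u)+\nabla\cdot\Big(\zeta\sum_j\eta_j\Pi q_j\Big).
\]
In the rest of the proof, $g,q,V,S,H$ without index denote the fields of $u$. Since $\hat q$ is divergence-free and $g-\hat g$ is the gradient of a function in $W^{1,p}_0(U)$,
\begin{equation}\label{eq:orth}
\int_U(q-\hat q)\cdot(g-\hat g)=0 .
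\end{equation}
For $F\in\{S,H\}$, the product rule gives $\hat F=\sum_j\eta_jF_j+\zeta E^F+T^F$, where
\begin{align*}
E^F&:=\sum_j\eta_j\big(\bar F(\nabla\bar u)-\bar F(\xi_j)\big)+\sum_j\eta_j\big(\bar F(\xi_j)-(F_j)_N\big)+\sum_j\Pi F_j\,\nabla\eta_j,\\
T^F&:=(1-\zeta)\Big(\bar F(\nabla\bar u)-\sum_j\eta_jF_j\Big)+\sum_j\eta_j\Pi F_j\,\nabla\zeta .
\end{align*}
Since $\sum_j\nabla\eta_j=0$ in $U$, we may replace $\Pi F_j$ by $\Pi(F_j-F_k)$ in $E^F$, for any $k$.

\step3 Size of the errors.

\noindent We claim that, with all integrals taken over $3Q_k\cap U$,
\begin{gather}
\sum_k\Big\langle\int\Psi_{|V_k|}(|\hat H-H_k|)\Big\rangle\lesssim N^{d-1+\theta},\label{eq:errH}\\
\sum_k\expec{Z_k}\lesssim N^{d-1+\theta},\label{eq:errS}
\end{gather}
where
\[
Z_k:=\int\Big(\sum_{j\sim k}|V_j-V_k|^2+|T^S|^{s'}+\Phi_{v_k}(|E^S|)+|\nabla E^S|+\frac{|E^S|}{\min\{r,1+\dist(\cdot,\partial U)\}}\Big).
\]
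By \eqref{eq:pot1} and \eqref{eq:pot2}, $\|E^F\|_{(\sigma)}+\|T^F\|_{(\sigma)}\lesssim N^\theta$ at every point. The fields $T^F$ are supported in a layer of volume $\lesssim N^{d-1}$, so their contributions are of the claimed size. So are those of $V_j-V_k$ and of $H_j-H_k$, by \eqref{eq:equiv}, \eqref{eq:sumdelta} and \eqref{eq:neigh}. We also have $\int_U(1+\dist(\cdot,\partial U))^{-1}\lesssim N^{d-1}\log N$. In view of \eqref{eq:sumdelta}, it remains to show that
\begin{equation}\label{eq:errloc}
r^{-d}\int_{3Q_k\cap U}\big\langle\Psi_{|V_k|}(|E^H|)+\Phi_{v_k}(|E^S|)+|\nabla E^S|+r^{-1}|E^S|\big\rangle\lesssim N^\theta\delta_k^2 .
\end{equation}
We use throughout that $v_j\lesssim v_k+\delta_k$ for $j\sim k$, and that $r^{-1}\le\delta_k$.

By H\"older's inequality, $\expec{\Psi_{|V_k|}(|Z|)}\lesssim\Psi_{v_k}(\|Z\|_{(s)})$ for any random variable $Z$. The first sum in $E^H$ is deterministic, and is controlled by \eqref{eq:ND} and \eqref{eq:neigh}. The other two sums have norm $\|\cdot\|_{(s)}\lesssim N^\theta(v_k+\delta_k)^{2/s}/r$. They contribute at most $N^\theta(v_k+\delta_k)^2/r^2\lesssim N^\theta\delta_k^2$.

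In $\Phi_{v_k}(|E^S|)$, the first sum is again controlled by \eqref{eq:ND} and \eqref{eq:neigh}. The second sum and the terms with $\Pi''$ are $\prec(v_k^{2/s'}+\delta_k^{2/s'})/r$, so they contribute at most $N^\theta(v_k^2r^{-2}+\delta_k^2)$. For the terms with $\Pi'$ we use $\Phi_v(t)\le t^{s'}$ and
\[
\big\langle|r^{-1}\Pi'(S_j-S_k)|^{s'}\big\rangle\lesssim\big(r^{-1}\min\{1,\delta_k\}\big)^{s'}\le r^{-1}\delta_k\le\delta_k^2 .
\]

Finally, $\bar S(\nabla\bar u)$ is a Lipschitz function of the bounded field $\bar V$, by \eqref{eq:ND}. Together with \eqref{eq:neigh}, \eqref{eq:pot1} and \eqref{eq:pot2}, this bounds the last two terms of \eqref{eq:errloc} by $r^{-1}\delta_k+N^\theta r^{-2}$. This proves \eqref{eq:errloc}.

\step4 Use of the coercivity estimate.

\noindent We claim that on an overwhelming event, for all $k$, all admissible $\tilde H\in L^s(U)$ and all $\vartheta>0$,
\begin{equation}\label{eq:test}
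\Big|\int_U\eta_k(\hat S-S_k)\cdot(\tilde H-H_k)\Big|\le\vartheta\int_{3Q_k\cap U}|\tilde V-V_k|^2+C_\vartheta N^\theta Z_k .
\end{equation}
The terms $\eta_j(S_j-S_k)$ and $T^S$ in $\hat S-S_k$ are handled pointwise, by \eqref{eq:equiv} and \eqref{eq:young}.

To treat $\zeta E^S$, let $B$ be a ball of radius at most $r$ with $2B\subset U$, and let $\psi\in W^{1,1}_0\cap L^{s'}(B)$. Let $\psi^\flat$ be the pointwise projection of $\psi$ onto the ball of radius $v_k^{2/s'}$. Then
\[
|\nabla\psi^\flat|\le|\nabla\psi|,\qquad v_k^{4/s-2}|\psi^\flat|^2\le\Phi_{v_k}(|\psi|),\qquad|\psi-\psi^\flat|^{s'}\le\Phi_{v_k}(|\psi|).
\]
If $v_k=0$ then $\psi^\flat=0$. Otherwise Lemma~\ref{lem:coer}(ii) and homogeneity give
\[
\Big|\int\psi^\flat\cdot(\tilde H-H_k)\Big|\le N^\theta\big(v_k^{2/s-1}\|\psi^\flat\|_{L^2}\|\tilde V-V_k\|_{L^2(2B)}+v_k^{2/s}\|\nabla\psi^\flat\|_{L^1}\big).
\]
For $\psi-\psi^\flat$ we use $|\tilde H-H_k|^s\lesssim|\tilde V-V_k|^2$ and Young's inequality. Altogether,
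\[
\Big|\int\psi\cdot(\tilde H-H_k)\Big|\le\vartheta\int_{2B}|\tilde V-V_k|^2+C_\vartheta N^\theta\int\big(\Phi_{v_k}(|\psi|)+|\nabla\psi|\big).
\]
Now cover the support of $\zeta$ by Whitney balls $B$, of radius a small multiple of $\min\{r,\dist(B,\partial U)\}$, whose doubles have bounded overlap. Let $(\chi_B)$ be an associated partition of unity. We apply the last estimate to $\psi=\chi_B\eta_k\zeta E^S$ and sum over $B$. This yields \eqref{eq:test}.

\step5 Conclusion.

\noindent For each $k$ we have the algebraic identity
\begin{multline*}
(S-S_k)\cdot(H-H_k)=(S-\hat S)\cdot(H-\hat H)+(S-S_k)\cdot(\hat H-H_k)\\
+(\hat S-S_k)\cdot(H-H_k)-(\hat S-S_k)\cdot(\hat H-H_k).
\end{multline*}
We multiply it by $\eta_k$, integrate over $U$ and sum over $k$. By \eqref{eq:equiv}, the left-hand side is comparable to $I$. The first term on the right vanishes by \eqref{eq:orth}. To the second term we apply \eqref{eq:young}. To the last two terms we apply \eqref{eq:test}, with $\tilde H=H$ and with $\tilde H=\hat H$. Since
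\[
\sum_k\int_{3Q_k\cap U}|V-V_k|^2\lesssim I+\sum_kZ_k ,
\]
we can absorb the terms that contain $u$ by taking $\vartheta$ small. On the event of Step~4 we obtain
\[
I\lesssim N^\theta\sum_kZ_k+\sum_k\int_{3Q_k\cap U}\Psi_{|V_k|}(|\hat H-H_k|).
\]
Outside this event, $I$ is bounded by a power of $L$. Hence \eqref{eq:errH} and \eqref{eq:errS} imply \eqref{eq:goal}.\qed

\section{Proofs of the concentration estimates}

\noindent We may assume that $L$ is large. The spectral gap is used only through the following theorem of Gromov and Milman \cite{GM}, see also \cite[Section~3.1]{Le}. If \eqref{eq:SG} holds and $\PP[a_L\in\mathcal A]\ge\frac14$, then
\begin{equation}\label{eq:GM}
\PP\Big[\inf_{a'\in\mathcal A}\|a_L-a'\|_*\ge t\Big]\le Ce^{-t/C}\qquad\text{for all }t>0,
\end{equation}
where $C$ depends only on $C_0$. We always take $t:=\log^2L$, so that the complementary event is overwhelming.

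\subsection{Proof of Lemma~\ref{lem:grad}}

We integrate \eqref{eq:mono} over $\T_L$. The first term on the right vanishes by the two corrector equations. By Fubini's theorem, the second one is at most $C\|a-a'\|_*^2\sup_z\int_{B(z)}|V|^2$. This is \eqref{eq:sens}.

Caccioppoli's inequality and Poincar\'e's inequality on an annulus give $\int_{B_\rho}|g|^p\lesssim\int_{B_{2\rho}\setminus B_\rho}|g|^p$ for all concentric balls. By Widman's hole-filling iteration \cite{Wi}, there is $\alpha=\alpha(d,p,\lambda)>0$ such that
\begin{equation}\label{eq:hole}
\int_{B(z)}|V|^2\lesssim R^{d-\alpha}\fint_{B_R(z)}|V|^2\qquad\text{for all }R\ge1 .
\end{equation}

Let $1\le R\le L/4$, and let $(x_i)$ be a $\frac12$-net of $\T_L$ with $\lesssim L^d$ points. Set
\[
Y_i:=\Big(\fint_{B_R(x_i)}|V|^2\Big)^{1/2},\qquad Y:=\max_iY_i .
\]
By stationarity $\expec{Y_i^2}\lesssim1$, so that $\mathcal A_i:=\{Y_i\le C\}$ has probability at least $\frac12$. By \eqref{eq:GM}, on an overwhelming event the medium lies within distance $t$ of every $\mathcal A_i$. Every ball of radius $R$ is covered by a bounded number of the balls $B_R(x_i)$. On this event, \eqref{eq:sens} and \eqref{eq:hole} therefore give
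\[
Y\lesssim1+tR^{-d/2}\sup_z\|V\|_{L^2(B(z))}\lesssim1+tR^{-\alpha/2}\,Y .
\]
We choose for $R$ a large multiple of $t^{2/\alpha}$ and absorb the last term. Then $Y\lesssim1$, and $\sup_z\int_{B(z)}|V|^2\lesssim R^d\lesssim(\log L)^{4d/\alpha}$.\qed

\subsection{Proof of Lemma~\ref{lem:av}}

The proof has three steps.

\step1 Reduction to pairs of nearby media.

\noindent Let $F$ be a continuous function on $\Omega_L$ bounded by a power of $L$, and let $z\ge L^{-d}$. Suppose that for every $\theta>0$ there is an overwhelming event $\mathcal G\subset\Omega_L$ such that
\begin{equation}\label{eq:pair}
|F(a)-F(a')|\lesssim L^\theta z\qquad\text{for all }a,a'\in\mathcal G\text{ with }\|a-a'\|_*\le t .
\end{equation}
We claim that $|F-\expec F|\prec z$. We may assume that $F$ is scalar. Let $\mu$ be a median of $F$. Applying \eqref{eq:GM} to $\mathcal G\cap\{F\le\mu\}$ and to $\mathcal G\cap\{F\ge\mu\}$ gives $|F-\mu|\prec z$. Taking the expectation allows us to replace $\mu$ by $\expec F$.

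We always include in $\mathcal G$ the gradient bound of Lemma~\ref{lem:grad} for the slopes under consideration. By \eqref{eq:sens}, the pairs in \eqref{eq:pair} then satisfy
\begin{equation}\label{eq:close}
[|V|^2+|V'|^2]_R\lesssim L^\theta,\qquad[D^2]_R\lesssim L^\theta R^{-d}\qquad\text{for }1\le R\le L .
\end{equation}

\step2 Proof of \eqref{eq:avS}, \eqref{eq:avH} and \eqref{eq:avV}.

\noindent By \eqref{eq:SH}, \eqref{eq:close} and H\"older's inequality, condition \eqref{eq:pair} holds with $z=R^{-d/2}$ for $(S)_R(x)$ and for $(a|g|^p)_R(x)$, and with $z=R^{-d/s}$ for $(H)_R(x)$. By the triangle inequality it holds with $z=R^{-d/2}$ for $F=[|V_{\xi'}-V_\xi|^2]_R^{1/2}(x)$. In this last case $\expec F^2\lesssim\expec{|V_{\xi'}-V_\xi|^2}$. Step~1 gives the three estimates.

\step3 Proof of \eqref{eq:avg}.

\noindent For $p\le2$ we have $\beta=d/2$, and the claim is contained in Step~2. Let $p>2$. Consider a pair as in \eqref{eq:pair} and the gradient field $f:=g'-g$. We test $f$ against the divergence-free fields
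\[
h=q\qquad\text{and}\qquad h=g_ie_j-g_je_i\quad(1\le i<j\le d),
\]
where $g_i$ now denotes the $i$-th component of $g$. Their means are $\expec q$ and $\xi_ie_j-\xi_je_i$. The latter vectors span $\xi^\perp$, while $|\expec q|\lesssim1$ and $\xi\cdot\expec q=\expec{a|g|^p}\ge\lambda$. Hence
\begin{equation}\label{eq:span}
|(f)_R|\lesssim\sum_h|(f)_R\cdot\expec h|\le\sum_h\Big(|(f\cdot h)_R|+\big|\big(f\cdot(h-\expec h)\big)_R\big|\Big).
\end{equation}

The point of this choice is that $h$ vanishes wherever the equation degenerates. From $(|g|+|g'|)^{p/2-1}|f|\lesssim D$ we deduce
\[
|q||f|\lesssim|V|D,\qquad
|g||f|\lesssim\begin{cases}|V|^{4/p-1}D&\text{if }p\le4,\\ D^{4/p}&\text{if }p\ge4.\end{cases}
\]
In the last case we used $(|g||f|)^{p/4}\le(|g|+|g'|)^{p/2-1}|f|$. By \eqref{eq:close} and H\"older's inequality,
\[
|(f\cdot h)_R|\lesssim L^\theta R^{-\min\{d/2,\,2d/p\}}.
\]

For the last term in \eqref{eq:span}, we include in $\mathcal G$ the bounds \eqref{eq:avS} and \eqref{eq:avH}, at all points and scales. Then \eqref{eq:dc2} applies with $\sigma=p$, $\gamma=\min\{1,d/p\}$ and $M\lesssim L^\theta$. Since $[|f|^p]_R\lesssim[D^2]_R\lesssim L^\theta R^{-d}$, we obtain
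\[
\big|\big(f\cdot(h-\expec h)\big)_R\big|\lesssim L^\theta R^{-d/p-\min\{1,d/p\}}.
\]
Thus \eqref{eq:pair} holds for $F=(g)_R(x)$ with $z=R^{-\beta}$.\qed

\subsection{Proof of Lemma~\ref{lem:per}}

By homogeneity we may assume $|\xi|=1$. Here $g,q$ are the fields of the medium $a$, and $g^L,q^L$ those of $a_L$. Let $R:=\sqrt L$. All averages are evaluated at the origin.

Each of the two pairs is stationary, and $\expec{g\cdot q}=\xi\cdot\expec q$ and $\expec{g^L\cdot q^L}=\xi\cdot\expec{q^L}$. Expanding the product, we find
\[
\big\langle\big((q-q^L)\cdot(g-g^L)\big)_R\big\rangle=-\big\langle\big(g\cdot(q^L-\expec{q^L})\big)_R\big\rangle-\big\langle\big(q\cdot(g^L-\xi)\big)_R\big\rangle .
\]
We apply \eqref{eq:dc2} to $(f,h)=(g,q^L)$ and to $(f,h)=(q,g^L)$. This requires quantitative information on the periodic fields only. By Lemmas~\ref{lem:grad} and~\ref{lem:av}, we may take $\gamma=\min\{1,d/s\}$ and a random constant $M\prec1$. By H\"older's inequality in probability, the right-hand side is then $\lesssim L^{\theta-\gamma/2}$.

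By \eqref{eq:coupling} and Lemma~\ref{lem:grad}, we also have $\expec{(|a-a_L|^2|V^L|^2)_R}\lesssim L^{\theta-\kappa}$. The region $|z|>L/4$ contributes an exponentially small amount to this average. Hence \eqref{eq:mono} yields
\[
\big\langle\big(|V-V^L|^2+|a-a_L|^2|V^L|^2\big)_R\big\rangle\lesssim L^{\theta-\min\{\gamma/2,\,\kappa\}}.
\]
The other terms of $\Delta_\xi$ are estimated by \eqref{eq:SH} and H\"older's inequality, at the cost of dividing the exponent by $s$.\qed

\section{Proof of the coercivity estimate}

\noindent We prove Lemma~\ref{lem:coer} in four steps. We write $f:=\tilde H-H$ and $\tilde D:=|\tilde V-V|$, so that
\begin{equation}\label{eq:triv}
|f|\lesssim\tilde D^{2/s}\le1+\tilde D .
\end{equation}

\step1 Test fields.

\noindent Let $\delta\in[\ell^{-1},1]$ be dyadic and let $1\le i\le d$. Since $\bar S$ is a homeomorphism, there is $\xi'$ with $\bar S(\xi')=\bar S(\xi)+\delta e_i$, and $|\xi'|\lesssim1$. By (ND), $|\bar H(\xi')-\bar H(\xi)|\lesssim\delta$. Hence \eqref{eq:diffV} gives $\expec{|V_{\xi'}-V_\xi|^2}\lesssim\delta^2$.

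Set $h:=S_{\xi'}-S_\xi$. One of $f,h$ is curl-free and the other is divergence-free, and $|\expec h-\delta e_i|\lesssim\ell^{-2}$. Let $M:=L^{\theta_1}$, with $\theta_1>0$ to be chosen. By Lemmas~\ref{lem:grad} and~\ref{lem:av}, and since $d\ge2$, the following holds on an overwhelming event. For all such $\delta$ and $i$, for all $1\le\rho\le\ell$, and at all points,
\begin{equation}\label{eq:good}
[|V_\xi|^2+|V_{\xi'}|^2]_\rho\le M,\quad|(h)_\rho-\delta e_i|\le\frac M\rho,\quad[|V_{\xi'}-V_\xi|^2]_\rho\le M(\delta^2+\rho^{-2}).
\end{equation}
Steps~2 and~3 are deterministic and take place on this event.

\step2 Proof of (i) by induction on scales.

\noindent Fix $b\in(\frac12,1)$ and let constants depend on $b$. We prove that everywhere
\begin{equation}\label{eq:ind}
|(f)_R|\le K\mu_R\quad\text{for }1\le R\le\ell,\qquad\text{where }\mu_R:=[\tilde D^2]_R^{1/2}+R^{-b},
\end{equation}
for some $K\lesssim M^{1/(1-b)^2}$. Statement (i) follows by taking first $b$ close to $1$ and then $\theta_1$ small.

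Let $R_0\ge2$ be chosen below, and let $K$ be a large multiple of $R_0$. By \eqref{eq:triv}, estimate \eqref{eq:ind} holds if $R\le R_0$, and it holds at every point where $\mu_R\ge1$. Let now $R>R_0$, assume \eqref{eq:ind} at all scales in $[1,R/2]$, and fix a point where $\mu_R<1$. Let $\delta$ be the smallest dyadic number not less than $\mu_R$. Then $R^{-b}\le\delta\le1$. With $h$ as in Step~1,
\begin{equation}\label{eq:split}
\delta|(f)_R\cdot e_i|\le|(f\cdot h)_R|+\big|\big(f\cdot(h-\delta e_i)\big)_R\big| .
\end{equation}
By \eqref{eq:equiv} and \eqref{eq:young}, $|f||h|\lesssim\tilde D^2+|V_{\xi'}-V_\xi|^2$. The first term in \eqref{eq:split} is therefore $\lesssim M\delta^2$.

We estimate the second term by \eqref{eq:dc}. For $1\le\rho\le R/2$, the induction hypothesis gives
\[
[|(f)_\rho|^2]_R^{1/2}\lesssim K(\delta+\rho^{-b}).
\]
In the same range, \eqref{eq:SH}, \eqref{eq:good} and the Cauchy--Schwarz inequality give
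\[
|\rho\nabla(h)_\rho|^2\lesssim[|h|]_\rho^2\lesssim M[|V_{\xi'}-V_\xi|^2]_\rho .
\]
We average this at scale $R$ and use the third bound in \eqref{eq:good} at that scale. For $\rho\ge2$ we also have $|\rho\nabla(h)_\rho|\lesssim M/\rho$, by the second bound in \eqref{eq:good}. Hence
\[
[|\rho\nabla(h)_\rho|^2]_R^{1/2}\lesssim M\min\{\delta,\rho^{-1}\}.
\]
For $\rho\le1$, H\"older's inequality, \eqref{eq:triv}, \eqref{eq:SH} and \eqref{eq:good} give
\[
\big[|(f)_\rho||\rho\nabla(h)_\rho|\big]_R\lesssim[|f|^s]_R^{1/s}\,[|h|^{s'}]_R^{1/s'}\lesssim M\delta .
\]
The first term on the right-hand side of \eqref{eq:dc} is $\lesssim K\delta M/R$. We insert these bounds into \eqref{eq:split}, divide by $\delta$ and sum over $i$:
\begin{align*}
|(f)_R|&\lesssim M\delta+\frac{KM}R\Big(1+\frac1\delta\int_1^R(\delta+\rho^{-b})\min\{\delta,\rho^{-1}\}\,d\rho\Big)\\
&\lesssim M\delta+\frac{KM}R\big(\log R+\delta^{b-1}\big).
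\end{align*}
Since $\delta\ge R^{-b}$, the last bracket is $\lesssim R^{b(1-b)}$. Moreover $R^{b(1-b)-1}=R^{-b}R^{-(1-b)^2}$. We conclude that
\[
|(f)_R|\le C_1M\big(1+KR^{-(1-b)^2}\big)\mu_R ,
\]
with $C_1\ge1$ independent of $K$ and $R_0$. Choose $R_0$ such that $R_0^{(1-b)^2}=2C_1M$. Then $K\ge R_0\ge2C_1M$, so the right-hand side is at most $K\mu_R$. This closes the induction.

\step3 Proof of (ii).

\noindent Let $\rho$ be the radius of $B$, so that $\|\psi\|_{L^1}\lesssim\rho\|\nabla\psi\|_{L^1}$. If $\rho\le\log^2L$, the claim follows from \eqref{eq:triv}. Otherwise set $R:=\rho/\log^2L$.

There is an admissible field $f^0$ on $\R^d$, supported in $2B$ and equal to $f$ on $\frac32B$, with $\|f^0\|_{L^s}\lesssim\|f\|_{L^s(2B)}$. If $f$ is a gradient, cut off its potential after subtracting the mean. If $f$ is divergence-free, cut off $f$ and correct the divergence in the annulus by Bogovski\u{\i}'s operator \cite[Section~III.3]{Ga}. Let $D^0$ be the analogue of $\tilde D$ for the field $H+f^0$. It is supported in $2B$, it equals $\tilde D$ on $\frac32B$, and $\|D^0\|_{L^2}^2\lesssim\|\tilde D\|^2_{L^2(2B)}+L^d$.

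With $P_\tau:=e^{\tau\triangle}$, we write
\[
\int\psi\cdot f=\int(\psi-P_2\psi)\cdot f^0-2\int_1^{R^2}\!\!\int\triangle P_\tau\psi\cdot P_\tau f^0\,d\tau+\int P_{R^2}\psi\cdot P_{R^2}f^0 .
\]
In the first term we use $|f^0|\lesssim1+D^0$. In the other terms we use (i), which gives $|P_\tau f^0|\le L^\theta([(D^0)^2]_{\sqrt\tau}^{1/2}+\tau^{-1/2})$. We split $D^0$ into its parts inside and outside $\frac32B$.

The outer part is at distance at least $\rho/2$ from the support of $\psi$. Its contribution is at most $L^Ce^{-c\log^2L}\|\psi\|_{L^1}\|D^0\|_{L^2}$, which is smaller than the right-hand side of (ii). For the remaining contributions we use
\[
\|P_\tau\psi\|_{L^2}+\|\tau\triangle P_\tau\psi\|_{L^2}\lesssim\|\psi\|_{L^2},\qquad
\|\psi-P_2\psi\|_{L^1}+\|\sqrt\tau\triangle P_\tau\psi\|_{L^1}\lesssim\|\nabla\psi\|_{L^1},
\]
together with $R^{-1}\|\psi\|_{L^1}\lesssim\log^2L\,\|\nabla\psi\|_{L^1}$. The integral in $d\tau/\tau$ costs a factor $\log L$, and (ii) follows.

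\step4 Proof of \eqref{eq:avH2}.

\noindent We check \eqref{eq:pair} for $F=(H)_R(x)$, including in $\mathcal G$ the event on which (i) holds. Given a pair $a,a'$, we apply (i) in the medium $a$ to the admissible field $\tilde H=H'$. The associated field is $\tilde V=V'$ if $p\ge2$, and $\tilde V=(a'/a)^{p'/2}V'$ if $p<2$. In both cases $|\tilde V-V|\lesssim D$. By \eqref{eq:close},
\[
|(H'-H)_R|\lesssim L^\theta(R^{-d/2}+R^{-1})\lesssim L^\theta R^{-1}.
\]
Step~1 of the proof of Lemma~\ref{lem:av} gives the claim.\qed

\appendix

\section{Proof of the div-curl estimate}

\noindent We prove Lemma~\ref{lem:dc}. Replacing $h$ by $h-c$, we may assume $c=0$. With $P_\tau=e^{\tau\triangle}$,
\[
\frac d{d\tau}P_{R^2-\tau}(P_\tau f\cdot P_\tau h)=-2P_{R^2-\tau}(\nabla P_\tau f:\nabla P_\tau h).
\]
For smooth fields, with summation over repeated indices,
\[
\partial_kf_i\,\partial_kh_i=\begin{cases}\partial_i(f_k\partial_kh_i)&\text{if $f$ is curl-free and $h$ is divergence-free},\\
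\partial_k(f_i\partial_ih_k-f_k\partial_ih_i)&\text{if $f$ is divergence-free and $h$ is curl-free}.\end{cases}
\]
The heat semigroup preserves both constraints. Hence $\nabla P_\tau f:\nabla P_\tau h$ is the divergence of a field bounded by $C|P_\tau f||\nabla P_\tau h|$. For $\tau\le R^2/4$, the kernel $G$ of $P_{R^2-\tau}$ satisfies $G+R|\nabla G|\lesssim R^{-d}e^{-|\cdot|/R}$. We move the divergence onto $G$, integrate over $\tau\in(0,R^2/4)$ and substitute $\tau=\rho^2$. This gives \eqref{eq:dc}.

For $R\le4$, estimate \eqref{eq:dc2} is H\"older's inequality. For $R>4$ we insert the following bounds into \eqref{eq:dc}. For all $\rho\le R/2$ we have $[|(f)_\rho|^\sigma]_R\lesssim[|f|^\sigma]_R$. For $\rho\le2$ we have $[|\rho\nabla(h)_\rho|^{\sigma'}]_R^{1/\sigma'}\lesssim M$, and for $\rho\ge2$ we have $|\rho\nabla(h)_\rho|\lesssim M\rho^{-\gamma}$. Integrating in $\rho$ yields \eqref{eq:dc2}.\qed

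\end{document}
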